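\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}

\title{Piecewise linear automorphisms of $\mathbf{Z}^n$ and property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

The orientation preserving piecewise linear automorphisms of $\Z^2$ form the Thompson group $T$, which is generated by $SL(2,\Z)$ and one tropical mutation \cite{U}. These generators make sense in every dimension. Let $\Gamma_n$ be the group of homeomorphisms of $\R^n$ generated by $SL(n,\Z)$ and
$$\mu:(x_1,x_2,\dots,x_n)\mapsto(x_1+\max(0,x_2),x_2,\dots,x_n).$$
It is the tropicalization of the group of birational maps generated by monomial maps and a cluster mutation. On the sphere of rays it acts faithfully by homeomorphisms which are piecewise integral projective in the sense of Thurston \cite[\S7]{CFP}.

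The group $\Gamma_2=T$ acts properly by isometries on a Hilbert space \cite{Fa}, and no infinite group of piecewise projective maps of the circle has Kazhdan's property (T) \cite{Co}. For $n\geq3$ the group $\Gamma_n$ contains both $T$ and the Kazhdan group $SL(n,\Z)$, and the problem is to decide whether it is itself a Kazhdan group. We solve it in all dimensions.

\begin{theorem}
For every $n\geq3$ the group $\Gamma_n$ is an infinite simple group with property (T).
\end{theorem}

In particular $SL(3,\Z)$ and a single mutation generate an infinite simple Kazhdan group of piecewise projective homeomorphisms of the $2$-sphere. We do not discuss whether $\Gamma_n$ contains all the orientation preserving piecewise linear automorphisms of $\Z^n$.

The closest earlier result is the theorem of Fournier-Facio, Sauer and Schesler \cite{FSS} that the higher Brin--Thompson groups, which act on a Cantor set, have property (T). Their proof also works with projections onto fixed point sets and with a carefully chosen origin. Kazhdan groups generated by linear maps and nonlinear shears appear in the work of Caprace and Kassabov \cite{CK} and of Bartholdi and Kassabov \cite{BK}. There the shears are polynomial, and the proofs rest on nilpotent subgroups. This does not apply to $\mu$, because the iterated differences of $\max(0,x)$ never vanish.

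Our proof starts from an action without fixed points in which $\mu$ has the least possible displacement. Such extremal actions are due to Shalom \cite{Sh}; see also \cite{Mi}. Commuting elements contribute nonnegative terms to the condition of extremality, a fact familiar from the work on $Aut(F_n)$ \cite{KKN}. We apply this to elements with disjoint supports and find that no nonzero vector is fixed by a congruence subgroup. Then the identity
\begin{equation}\label{sort}
\max(a,b)^++\min(a,b)^+=a^++b^+
\end{equation}
gives a relation between four conjugates of $\mu$. It forces a certain spectral measure to behave like an almost invariant probability measure for the action of $T$ on the circle, and this leads to a contradiction.

In Section 2 we study supports of elements of $\Gamma_n$ and prove simplicity. Section 3 recalls what we need about property (T). In Section 4 we analyse the representation attached to an extremal action, and in Section 5 we finish the proof inside a copy of $T$. The Appendix contains two facts about $SL(n,\Z)$.

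\subsection{Notations}\leavevmode

\noindent From now on $n\geq3$, $\Gamma=\Gamma_n$ and $L=SL(n,\Z)$. The kernel of reduction modulo $N$ in $L$ is $L(N)$.\\
$N\to\infty$ refers to the positive integers ordered by divisibility.\\
$e_1,\dots,e_n$ is the standard basis and $x_1,\dots,x_n$ are the coordinates. We also write $x,y,t$ for $x_1,x_2,x_3$.\\
A {\it form} is a linear form with integer coefficients, and $\varphi^+=\max(0,\varphi)$.\\
$P_m\subset L$ is the stabilizer of a form $m$.\\
$s(w,\varphi)$ is the shear $v\mapsto v+\varphi(v)w$. Here $w\in\Z^n$, and $\varphi$ is a piecewise linear function invariant under translations along $w$.\\
A {\it mutation} is a shear $s(w,m^+)$, where $w$ is a primitive vector and $m$ is a primitive form with $m(w)=0$. Thus $\mu=s(e_1,y^+)$.\\
Cones need not be convex. In inclusions and intersections of cones the origin is ignored. A closed cone is {\it small} if some form is positive on all its nonzero points.\\
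A map is {\it supported} in a cone if it is the identity outside of it.

\section{Piecewise linear automorphisms}

\subsection{Mutations}
Every element of $\Gamma$ is linear on each cone of some finite rational fan, and its linear pieces belong to $L$. If $g(v+\lambda w)=g(v)+\lambda w'$ for all $v\in\R^n$ and $\lambda\in\R$, then
\begin{equation}\label{conj}
g\,s(w,\varphi)\,g^{-1}=s(w',\varphi\circ g^{-1}).
\end{equation}
Since $n\geq3$, all mutations are conjugate under $L$. We have $s(w,m)=s(w,m^+)\,s(-w,(-m)^+)$, so the mutations generate $\Gamma$.

\subsection{The birational group}
This subsection is not used in the proof. Let $\widetilde\Gamma$ be the group of birational maps of $(\mathbf{C}^*)^n$ generated by the monomial action of $L$ and by the map which multiplies $X_1$ by $1+X_2$. Replacing products by sums and sums by maxima gives a surjection $\widetilde\Gamma\to\Gamma$, as in \cite{U}.

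The group $\widetilde\Gamma$ does not have property (T). Indeed, the number of contracted hypersurfaces is bounded on any Kazhdan group of birational maps \cite{CC}, while multiplication of $X_1$ by $\prod_{j=1}^k(1+X_2X_3^j)$ contracts at least $k$ of them. So the Theorem depends on relations which appear only after tropicalization.

\subsection{Small supports}

\begin{lemma}\label{move}
Let $d\geq2$ and $N\geq1$. Let $C\subset\R^d$ be a small cone and $\Omega\subset\R^d$ a nonempty open cone. Then $\gamma C\subset\Omega$ for some $\gamma\in SL(d,\Z)$ congruent to $1$ modulo $N$.
\end{lemma}

\begin{proof}
Take a form $f$ positive on $C$, a nonzero integer vector $u\in\ker f$, an integer vector $u'\in\Omega$ independent of $u$, and a form $f'$ with $f'(u')=0$ and $f'(u)>0$. For large $k$ the form $f'$ is positive on $C'=s(u,kNf)C$. For large $k'$ we then have $s(u',k'Nf')C'\subset\Omega$.
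\end{proof}

\begin{lemma}\label{gen}
Some element of $\Gamma$ maps the half-space $y\geq0$ onto a small cone. The conjugates of $\mu$ which are supported in small cones generate $\Gamma$.
\end{lemma}

\begin{proof}
Put $\psi=x_1-\sum_{j\geq2}|x_j|$ and $g=s(e_1,\sum_{j\geq2}|x_j|)\in\Gamma$. The element $r=g\,s(e_2,x^+)\,g^{-1}$ is conjugate to $\mu$. It is the identity where $\psi\leq0$, so it is supported in the small cone $\psi\geq0$, and it satisfies $y\circ r=y+\psi^+$. Hence $r$ and all its conjugates under $P_y$ strictly increase $y$ at every point which they move.

By Lemma \ref{move} in dimension $n-1$, every ray of the hyperplane $y=0$ is moved by one of these conjugates. By compactness finitely many of them suffice. Their product $\rho$ sends every nonzero point with $y\geq0$ to a point with $y>0$, which is the first statement.

So $\rho\mu\rho^{-1}$ is supported in a small cone, and $\mu=\rho^{-1}(\rho\mu\rho^{-1})\rho$ belongs to the subgroup in the second statement. That subgroup is normalized by $L$, so it contains all the mutations.
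\end{proof}

The next argument is the classical one of Higman and Epstein.

\begin{proposition}\label{simple}
The group $\Gamma$ is simple.
\end{proposition}

\begin{proof}
Let $K$ be a normal subgroup and $1\neq\kappa\in K$. Then $\kappa$ moves some ray, so $\kappa\Omega\cap\Omega=\emptyset$ for a nonempty open cone $\Omega$. If $a,b$ are supported in $\Omega$, then $[a,b]=[[a,\kappa],b]\in K$.

By Lemmas \ref{move} and \ref{gen}, each of the half-spaces $y\geq0$ and $y\leq0$ can be mapped by $\Gamma$ into any nonempty open cone. So two elements which are the identity on a common nonempty open cone can be conjugated to elements supported in $y\leq0$, and then to elements supported in $\Omega$. Their commutator is therefore in $K$. Apply this to
$$a=s(e_2,x^+),\qquad b=s\bigl(e_3,\,(y-(-x)^+)^+-(-y-(-x)^+)^+\bigr).$$
The element $b$ is in $\Gamma$ by \eqref{conj}. Both are the identity on $|y|<-x$, both preserve $x$, and $b=s(e_3,y)$ where $x\geq0$. So $[a,b]=s(\pm e_3,x^+)$ is a mutation, and $K=\Gamma$.
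\end{proof}

\section{Property (T)}

\subsection{Known results}
The standard reference is \cite{BHV}. An {\it action} will be an affine isometric action $g\cdot v=\pi(g)v+b(g)$ on a complex Hilbert space $H$, with $\pi$ unitary. We write $H^A$ for the space of $\pi(A)$-invariant vectors. We use the following facts.

\begin{itemize}
\item[(a)] A countable group has property (T) if and only if each of its actions has a fixed point \cite[Theorem 2.12.4]{BHV}. An action with a bounded orbit has a fixed point.
\item[(b)] The group $L$ has property (T) \cite[Theorem 4.2.5]{BHV}.
\item[(c)] The pair $(SL(2,\Z)\ltimes\Z^2,\Z^2)$ has relative property (T) \cite[Theorem 4.2.2]{BHV}. Hence $\Z^2$ has a fixed point in every action of $SL(2,\Z)\ltimes\Z^2$ \cite{Jo}.
\item[(d)] The $M$-th powers of the elementary matrices generate a subgroup of $L$ containing $L(M^2)$. This combines \cite{Ti} and \cite{BMS}.
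\end{itemize}

\subsection{Nearest fixed points}
Consider an action of $\Gamma$ and a subgroup $A$ with a fixed point. Let $\xi_A$ be its fixed point nearest to the origin, and let $Q_A$ be the orthogonal projection onto $(H^A)^\perp$. For a cyclic group we use its generator as the index. Then $\xi_A=Q_A\eta$ for every point $\eta$ fixed by $A$, and $b(a)=(1-\pi(a))\xi_A$ for $a\in A$. Since $g\cdot\xi_A$ is fixed by $gAg^{-1}$, we have
\begin{equation}\label{transport}
\xi_{gAg^{-1}}=\pi(g)\xi_A+Q_{gAg^{-1}}\,b(g).
\end{equation}

Finitely many commuting subgroups with fixed points have a common fixed point, since their product has bounded orbits. Their projections commute. So for two such subgroups $A,B$,
\begin{equation}\label{positive}
\langle\xi_A,\xi_B\rangle=\|Q_B\xi_A\|^2.
\end{equation}

For a primitive form $m$ put
$$M_m=\{s(w,m^+):w\in\Z^n,\ m(w)=0\}\cong\Z^{n-1}.$$
The group $P_m$ normalizes $M_m$ and acts on it through $SL(n-1,\Z)$. By (c), applied to coordinate planes of $\ker m$, the group $M_m$ has a fixed point. In particular every conjugate of $\mu$ has a fixed point.

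\subsection{An extremal action}

\begin{lemma}\label{extremal}
Suppose that $\Gamma$ does not have property (T). Then it has an action in which $L$ fixes the origin, $b(\mu)\neq0$, the vectors $b(g)$ span a dense subspace, $H^\Gamma=0$, and
\begin{equation}\label{harm}
\langle b(\mu),(1-\pi(\mu))v\rangle=0\qquad\text{for all }v\in H^L.
\end{equation}
\end{lemma}

\begin{proof}
Take an action without fixed points. The fixed set $F$ of $L$ is nonempty, and $\delta(v)=\|\mu\cdot v-v\|$ does not vanish on it. For every $k\geq2$ there is $v_k\in F$ such that
$$\delta(v)\geq(1-1/k)\,\delta(v_k)\quad\text{whenever } v\in F,\ \|v-v_k\|\leq k\,\delta(v_k).$$
Otherwise we could construct a Cauchy sequence in $F$ along which $\delta$ decreases geometrically.

Move the origin to $v_k$, divide the norm by $\delta(v_k)$, and take an ultraproduct over $k$. In the resulting action $L$ fixes the origin and $\|b(\mu)\|=1$. By property (T) of $L$, every $L$-invariant vector $v$ of the ultraproduct is represented by $L$-invariant vectors. Hence $\|b(\mu)-(1-\pi(\mu))v\|\geq1$ for all such $v$, which gives \eqref{harm}.

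Finally restrict to the closed span of the vectors $b(g)$, which is invariant. For a mutation $g$ the vector $b(g)=(1-\pi(g))\xi_g$ is orthogonal to the $\Gamma$-invariant vectors. By the cocycle identity the same holds for all $g$, so $H^\Gamma=0$ after restriction.
\end{proof}

In the next two sections we fix such an action and derive a contradiction. By \eqref{transport}, $\xi_{\gamma A\gamma^{-1}}=\pi(\gamma)\xi_A$ for $\gamma\in L$.

\section{The representation of an extremal action}

\subsection{Congruence subgroups}
Let $\Pi$ be the orthogonal projection onto the closure of $\bigcup_NH^{L(N)}$. It commutes with $\pi(L)$.

\begin{lemma}\label{hull}
Let $C$ be a small cone, $\Omega$ a nonempty open cone, $v\in H$, $\gamma_0\in L$ and $N\geq1$. Then $\pi(\gamma_0)\Pi v$ belongs to the closed convex hull of
$$\{\pi(\gamma)v:\ \gamma\in L(N)\gamma_0,\ \gamma C\subset\Omega\}.$$
\end{lemma}

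\begin{proof}
By Lemma \ref{move} there is a basis of $\Z^n$ whose positive orthant $O$ lies in $\Omega$. Let $M$ be a multiple of $N$, and let $\Sigma$ be the monoid generated by the $M$-th powers of the elementary matrices $1+E_{ij}$ in this basis. It maps $O$ into itself. By (d), the group $G$ generated by $\Sigma$ satisfies $L(M^2)\subset G\subset L(M)$.

Choose $\gamma_1\in L(M^2)\gamma_0$ with $\gamma_1C\subset O$. The closed convex hull of $\pi(\Sigma\gamma_1)v$ lies in the hull of the statement and is mapped into itself by $\pi(\Sigma)$. Its vector of least norm is therefore $G$-invariant. So this vector is the projection of $\pi(\gamma_1)v$ to $H^G$, which is also the projection of $\pi(\gamma_0)v$. As $M\to\infty$ it converges to $\Pi\pi(\gamma_0)v$.
\end{proof}

\begin{proposition}\label{nocong}
$H^{L(N)}=0$ for every $N$.
\end{proposition}

\begin{proof}
Let $r$ be a conjugate of $\mu$ supported in a small cone $C$. Suppose that $h\in\Gamma$ is the identity on an open cone $\Omega$, and that $\gamma\in L$ maps $C$ into $\Omega$. Then $h$ commutes with $\gamma r\gamma^{-1}$. By \eqref{transport} the vector $u=\pi(\gamma)\xi_r$ satisfies $(1-\pi(h))u=Q_{\gamma r\gamma^{-1}}b(h)$, so
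\begin{equation}\label{disjoint}
\langle b(h),(1-\pi(h))u\rangle=\|(1-\pi(h))u\|^2=\|Q_{\gamma r\gamma^{-1}}b(h)\|^2.
\end{equation}

We first show that $\Pi\xi_r=0$. Take $h=\mu$ and $\Omega=\{y<0\}$. The inequality
$$\|(1-\pi(\mu))u\|^2\leq\operatorname{Re}\langle b(\mu),(1-\pi(\mu))u\rangle$$
defines a closed convex set. By \eqref{disjoint} and Lemma \ref{hull}, this set contains the closure $Y$ of $\pi(L)\Pi\xi_r$. On the image of $\Pi$ the representation of $L$ extends continuously to the compact group $\varprojlim L/L(N)$, and $Y$ is an orbit of this group. Integrate the inequality over $Y$. The barycenter of $Y$ lies in $H^L$, so the right hand side gives $0$ by \eqref{harm}. Hence $\pi(\mu)$ fixes every point of $Y$. So $\Pi\xi_r$ is invariant under all mutations, and it vanishes.

Now let $v\in H^{L(N)}$ and $\varepsilon>0$. Choose a finite sum $v'=\sum c_ib(g_i)$ with $\|v-v'\|<\varepsilon$. On some nonempty open cone $\Omega$, each $g_i^{-1}$ coincides with an element $\lambda_i\in L$. Then $h_i=g_i\lambda_i$ is the identity on $\Omega$, and $b(h_i)=b(g_i)$.

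Consider the real linear functional $u\mapsto\sum_i\operatorname{Re}\langle b(h_i),(1-\pi(h_i))u\rangle$. If $\gamma C\subset\Omega$, its value at $\pi(\gamma)\xi_r$ is $\sum_i\|Q_{\gamma r\gamma^{-1}}b(g_i)\|^2$. By Lemma \ref{hull}, the vector $\Pi\xi_r=0$ is in the closed convex hull of those $\pi(\gamma)\xi_r$ for which moreover $\gamma\in L(N)$. So $\|Q_{\gamma r\gamma^{-1}}v'\|<\varepsilon$ for some $\gamma\in L(N)$. As $\pi(\gamma)v=v$, we get
$$\|Q_rv\|=\|Q_{\gamma r\gamma^{-1}}v\|<2\varepsilon.$$
Thus $v$ is invariant under every such $r$. By Lemma \ref{gen}, $v\in H^\Gamma=0$.
\end{proof}

\subsection{Spectral measures}
Let $H_m$ be the closure of $\bigcup_MH^{P_m\cap L(M)}$. The vector $\Xi_m=\xi_{M_m}$ is $P_m$-invariant, so its spectral measure for $M_m$ is invariant under $SL(n-1,\Z)$. By Lemma \ref{torus} of the Appendix,
$$\Xi_m=\Xi_m^{ac}+\sum_\chi\Xi_m^\chi.$$
Here the first term has a multiple of Haar measure as its spectral measure, and the others are eigenvectors of $M_m$ for characters $\chi$ of finite order. The first term is fixed by $P_m$, and $\Xi_m^\chi$ is fixed by $P_m\cap L(M)$ when $\chi^M=1$. For a mutation $\nu\in M_m$ it follows that
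\begin{equation}\label{decomp}
\xi_\nu=Q_\nu\Xi_m\in H_m,\qquad(1-Q_\nu)\Xi_m=\sum_{\chi(\nu)=1}\Xi_m^\chi.
\end{equation}

Let $U\cong\Z^{n-1}$ be the group of the linear shears $s(e_1,f)$, and $U^N$ its subgroup of $N$-th powers. The following lemma is close to arguments of Bekka \cite{Be}.

\begin{lemma}\label{ac}
For $v\in H_x$, the spectral measure of $v$ for the group $U$ is absolutely continuous.
\end{lemma}

\begin{proof}
We may assume that $v$ is fixed by $P_x\cap L(M)$. Let $S=SL(n-1,\Z)$ act on the last $n-1$ coordinates. The orbit $\pi(S)v$ is finite, and the sum of its spectral measures is $S$-invariant. By Lemma \ref{torus}, $v=v'+v''$, where $v'$ has absolutely continuous spectral measure and $v''$ is a sum of eigenvectors of $U$ for characters of finite order. The vector $v''$ is fixed by $S\cap L(M)$. We must show that it vanishes.

Let $v_N$ be the projection of $v$ to the vectors invariant under all $s(e_1,Nx_j)$ with $j\geq3$. The characters trivial on these shears have Haar measure zero, so $v_N\to v''$ as $N\to\infty$. Since $v$ is fixed by the shears $s(e_2,Mx_j)$, the vector $v_N$ is also the projection of $v$ to the invariants of the abelian group
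$$\langle\, s(e_1,Nx_j),\ s(e_2,Mx_j):\ j\geq3\,\rangle.$$
The element $s(e_2,Mx)$ normalizes this group and fixes $v$. So it fixes $v_N$, and hence $v''$. The index $2$ can be replaced by any index $i\geq2$. Therefore $v''$ is fixed by the group $R_M=\{s(w,Mx):x(w)=0\}$.

Put $\varepsilon_N=\sup_{u\in U^N}\|\pi(u)v''-v''\|$, which tends to $0$. By Lemma \ref{factor}, if $M$ divides $N$ then no element of $L(MN)$ moves $v''$ by more than $2\varepsilon_N$. The projection of $v''$ to $H^{L(MN)}$ lies in the closed convex hull of its orbit, and it is zero by Proposition \ref{nocong}. So $\|v''\|\leq2\varepsilon_N$, and $v''=0$.
\end{proof}

\subsection{The vector $\xi$}
Consider the commuting mutations
$$c=s(e_3,x^+),\qquad\mu_+=s(e_3,y^+),\qquad\mu_-=s(e_3,(-y)^+),$$
and put $\xi=\xi_c$. This vector is nonzero because $b(\mu)\neq0$, and we rescale so that $\|\xi\|=1$. By \eqref{decomp} it belongs to $H_x$.

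\begin{lemma}\label{fixed}
$\pi(\mu_\pm)\xi=\xi$.
\end{lemma}

\begin{proof}
The linear shear $s(e_1,y)$ commutes with $\mu_\pm$, so it fixes $\xi_{\mu_\pm}$. By Lemma \ref{ac}, $\xi$ is orthogonal to all the vectors fixed by this shear. Now \eqref{positive} gives $Q_{\mu_\pm}\xi=0$.
\end{proof}

\begin{lemma}\label{tight}
Let $g_1=s(e_1,-Ny^+)$ and $g_2=s(e_1,N(-y)^+)$. Then
$$(1-\pi(g_1))(1-\pi(g_2))\xi\to0\qquad\text{as }N\to\infty.$$
\end{lemma}

\begin{proof}
Put $g_3=g_1g_2=s(e_1,-Ny)\in L$ and $g_0=1$. By \eqref{conj}, the elements $c_i=g_icg_i^{-1}$ for $i=0,1,2,3$ are the shears along $e_3$ by the functions
$$x^+,\qquad\max(x,x+Ny)^+,\qquad\min(x,x+Ny)^+,\qquad(x+Ny)^+.$$
They commute with each other and with $\mu_+$, and \eqref{sort} says that
$$c_1c_2=c_0c_3.$$

Write $Q_i=Q_{c_i}$ and $P=1-Q_{\mu_+}$. Let $\eta$ be the image under $P$ of a common fixed point of the $c_i$. The $g_i$ commute with $\mu_+$, and $P\xi=\xi$ by Lemma \ref{fixed}. So \eqref{transport} gives
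$$Q_i\eta=P\xi_{c_i}=\pi(g_i)\xi+Q_iPb(g_i).$$
Here $b(g_0)=b(g_3)=0$ and $b(g_2)=b(g_1^{-1})$. The element $g_1$ is an $N$-th power in $M_y$, and $Pb(g_1^{\pm1})=(1-\pi(g_1^{\pm1}))P\Xi_y$. This tends to $0$ by the second formula of \eqref{decomp}. Thus
\begin{equation}\label{approx}
Q_i\eta-\pi(g_i)\xi\to0\qquad(i=0,1,2,3).
\end{equation}
Moreover $\|Q_0Q_3\eta\|^2=\langle\xi,\pi(g_3)\xi\rangle\to0$, by Lemma \ref{ac} and the Riemann--Lebesgue lemma.

A vector invariant under three of the $c_i$ is invariant under the fourth. Hence the projection $Q_0+Q_3-2Q_0Q_3$ vanishes on $\ker Q_1\cap\ker Q_2$. All these projections commute, so the operator
$$Z=Q_1+Q_2-Q_0-Q_3+2Q_0Q_3$$
satisfies $0\leq Z\leq2$. By \eqref{approx} each $\|Q_i\eta\|$ tends to $1$. Therefore $\|Z\eta\|^2\leq2\langle Z\eta,\eta\rangle\to0$. Using \eqref{approx} again, we get $(\pi(g_1)+\pi(g_2)-1-\pi(g_1g_2))\xi\to0$.
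\end{proof}

\section{The Thompson group $T$}

\subsection{A measure on characters}
Let $T\subset\Gamma$ be generated by $\mu_+$ and by $SL(2,\Z)$ acting on the coordinates $(y,t)$. It contains $\mu_-$. In this section supports and forms are taken in the plane $(y,t)$. Let $\Lambda(M)$ be the principal congruence subgroup of level $M$ in this $SL(2,\Z)$. For $\tau\in T$ put
$$|\tau|=\|\pi(\tau)\xi-\xi\|.$$
This function is symmetric and subadditive. We have $|\mu_\pm|=0$ by Lemma \ref{fixed}. Since $\xi\in H_x$,
$$\epsilon_M:=\sup_{\gamma\in\Lambda(M)}|\gamma|\to0\qquad\text{as }M\to\infty.$$

Let $\mathcal P$ be the additive group of piecewise linear functions $\varphi(y,t)$ with $s(e_1,\varphi)\in\Gamma$. It is countable and contains the forms and $(\pm y)^+$. It is stable under composition with $T$, because $\tau^{-1}s(e_1,\varphi)\tau=s(e_1,\varphi\circ\tau)$.

Let $\sigma$ be the spectral measure of $\xi$ for the representation $\varphi\mapsto\pi(s(e_1,\varphi))$. It is a probability measure on the characters of $\mathcal P$. Its image under $\tau$ is the spectral measure of $\pi(\tau)\xi$, so for every Borel set $B$
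\begin{equation}\label{almost}
|\sigma(\tau B)-\sigma(B)|\leq2|\tau|.
\end{equation}

Let $E(\varphi)$ be the set of characters $\chi$ for which $\chi(\varphi)$ has infinite order. Clearly $E(\varphi\pm\psi)\subset E(\varphi)\cup E(\psi)$. By Lemma \ref{ac} we have $\sigma(E(y))=1$, so
\begin{equation}\label{one}
\sigma(E(y^+))+\sigma(E((-y)^+))\geq1.
\end{equation}
We will show that both terms vanish.

\begin{lemma}\label{sides}
If $f=y\circ\tau$ with $\tau\in T$, then $\sigma\bigl(E(f^+)\cap E((-f)^+)\bigr)\leq2|\tau|$.
\end{lemma}

\begin{proof}
By \eqref{almost} it is enough to treat $\tau=1$. Write $\alpha=\chi(y^+)$ and $\beta=\chi((-y)^+)$. Given $\varepsilon>0$, Lemma \ref{tight} provides $N_0$ such that
$$\int|1-\alpha^N|^2\,|1-\beta^N|^2\,d\sigma\leq\varepsilon$$
for all positive multiples $N$ of $N_0$. If $\alpha$ and $\beta$ have infinite order, expanding the integrand shows that its Ces\`aro mean over these $N$ is at least $4$. So the intersection has measure at most $\varepsilon/4$.
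\end{proof}

\subsection{Elements with small support}
For $\tau\in T$ put
$$A(\tau)=\bigcup_\ell E(\ell\circ\tau-\ell),\qquad a(\tau)=\sigma(A(\tau)),$$
where $\ell$ runs over the forms in $y,t$. We have $\ell\circ\tau_1\tau_2-\ell=(\ell\circ\tau_1-\ell)\circ\tau_2+(\ell\circ\tau_2-\ell)$, and $SL(2,\Z)$ permutes the forms. So \eqref{almost} gives
\begin{equation}\label{subadd}
a(\tau_1\tau_2)\leq a(\tau_1)+a(\tau_2)+2|\tau_2|,\qquad a(\gamma\tau\gamma^{-1})\geq a(\tau)-2|\gamma|
\end{equation}
for $\gamma\in SL(2,\Z)$.

\begin{lemma}\label{small}
If $\tau\in T$ is supported in a small sector, then $a(\tau)\leq1/k+12k|\tau|$ for every integer $k\geq1$.
\end{lemma}

\begin{proof}
First let $\tau_1,\tau_2\in T$ be supported in disjoint small convex sectors $C_1,C_2$. We claim that
\begin{equation}\label{pair}
\sigma(A(\tau_1)\cap A(\tau_2))\leq12(|\tau_1|+|\tau_2|).
\end{equation}
The real linear functions which are positive on $C_1$ and negative on $C_2$ make up a nonempty open cone. By Lemma \ref{move} in the dual plane, this cone contains three pairwise independent forms $y\circ\gamma$ with $\gamma\in\Lambda(M)$.

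If $\chi\in A(\tau_i)$, the forms $\ell$ with $\chi\notin E(\ell\circ\tau_i-\ell)$ make up a proper saturated subgroup of $\Z^2$. It contains at most one of our three forms. So if $\chi\in A(\tau_1)\cap A(\tau_2)$, one of the three forms, say $f$, satisfies
$$\chi\in E(f\circ\tau_1-f)\cap E(f\circ\tau_2-f).$$
Since $\tau_i$ preserves $C_i$ and is the identity elsewhere,
$$f\circ\tau_1-f=f^+\circ\tau_1-f^+,\qquad f\circ\tau_2-f=(-f)^+-(-f)^+\circ\tau_2.$$
Hence $\chi\in E(f^+\circ\tau_1^i)\cap E((-f)^+\circ\tau_2^j)$ for some $i,j\in\{0,1\}$. These two functions are the positive and the negative part of $f\circ\tau_1^i\tau_2^j$. By Lemma \ref{sides} the last intersection has measure at most $2(\epsilon_M+i|\tau_1|+j|\tau_2|)$. Summing over $f,i,j$ and letting $M\to\infty$ gives \eqref{pair}.

Now use Lemma \ref{move} to choose $k$ conjugates of $\tau$ under $\Lambda(M)$ which are supported in pairwise disjoint small convex sectors. The union of the corresponding sets $A(\cdot)$ has measure at most $1$. By \eqref{subadd} and \eqref{pair},
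$$1\geq k\,(a(\tau)-2\epsilon_M)-\binom k2\cdot24\,(|\tau|+2\epsilon_M).$$
It remains to let $M\to\infty$.
\end{proof}

\begin{lemma}\label{frag}
Let $\nu$ be $\mu_+$ or $\mu_-$. For every $M$ we can write $\nu=\tau_1\tau_2\tau_3$, where each $\tau_i\in T$ is supported in a small sector and $|\tau_i|\leq12\epsilon_M$.
\end{lemma}

\begin{proof}
The element $\nu$ is supported in a closed half-plane $D$ bounded by two rays $p,-p$, and it moves every ray in the interior of $D$. Elements of $T$ preserve the orientation of the circle of rays. So if $h\in T$ fixes one of the rays $\pm p$ and moves the other, then $h$ or $h^{-1}$ maps $D$ onto a proper subsector of $D$. Such a subsector is small.

Take $\gamma\in\Lambda(M)$ with $\gamma p\neq\pm p$. The previous remark applies to $\gamma\nu\gamma^{-1}$. So for $h_0=\gamma\nu^{\pm1}\gamma^{-1}$, with a suitable sign, the sector $h_0D$ is small. The element $r=h_0\nu h_0^{-1}$ is supported in $h_0D$ and moves every ray of its interior.

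By Lemma \ref{move} there is $\gamma'\in\Lambda(M)$ such that $p$ is interior to $\gamma'h_0D$. This sector is small, so it does not contain $-p$. The remark now applies to $\gamma'r\gamma'^{-1}$. For $h=\gamma'r^{\pm1}\gamma'^{-1}$, with a suitable sign, both $h$ and $h\nu h^{-1}$ are supported in small sectors. We write
$$\nu=h^{-1}\cdot(h\nu h^{-1})\cdot h.$$
Since $|\nu|=0$, we have $|h_0|\leq2\epsilon_M$, $|r|\leq4\epsilon_M$, $|h|\leq6\epsilon_M$ and $|h\nu h^{-1}|\leq12\epsilon_M$.
\end{proof}

\begin{proof}[Proof of the Theorem]
Lemmas \ref{small} and \ref{frag} together with \eqref{subadd} give
$$a(\mu_\pm)\leq3/k+432\,k\,\epsilon_M+48\,\epsilon_M$$
for all $k$ and $M$. Letting first $M$ and then $k$ go to infinity, we get $a(\mu_\pm)=0$. But $t\circ\mu_\pm-t=(\pm y)^+$, so $\sigma(E((\pm y)^+))=0$. This contradicts \eqref{one}.

So the action of Lemma \ref{extremal} does not exist, and $\Gamma$ has property (T). It is infinite since it contains $L$, and it is simple by Proposition \ref{simple}.
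\end{proof}

\section{Appendix. Two facts about $SL(n,\Z)$}

The first fact is due to Burger \cite{Bu}. We include a short proof.

\begin{lemma}\label{torus}
Let $d\geq2$. A finite $SL(d,\Z)$-invariant measure on the torus dual to $\Z^d$ is the sum of a multiple of Haar measure and a measure carried by the torsion points.
\end{lemma}

\begin{proof}
Subtract the part carried by the torsion points and call the remainder $\theta$. Fix $k\geq1$ and a basis $f_1,\dots,f_d$ of $\Z^d$. Let $F$ be the span of $f_2,\dots,f_d$, and let $K$ be the group of characters trivial on $kF$. Under $SL(d,\Z)$ the set $K$ has infinitely many translates, and two distinct ones meet only in torsion points. So $\theta(K)=0$.

The vectors $k(f_1+f)$ with $f\in F$ lie in one orbit, so $\widehat\theta$ has the same value on all of them. Averaging over large boxes in $F$ gives $\widehat\theta(kf_1)=\int_K\chi(kf_1)\,d\theta=0$. Thus all nontrivial Fourier coefficients of $\theta$ vanish.
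\end{proof}

The second fact is the usual stable range argument. We keep the notation of Lemma \ref{ac}.

\begin{lemma}\label{factor}
If $M$ divides $N$, then $L(MN)\subset R_M\,U^N\,R_M\,U^N\,(S\cap L(M))$.
\end{lemma}

\begin{proof}
Let $\gamma\in L(MN)$, and write its first column as $(a,Mq)$ with $q\in\Z^{n-1}$. Then $a\equiv1$ modulo $MN$, and $(a,q)$ is primitive. Left multiplication by $R_M$ replaces $q$ by $q+aw$ with $w$ arbitrary. As $n-1\geq2$, we can make $q$ primitive in this way. Left multiplication by $U^N$ replaces $a$ by $a+MNf(q)$ with $f$ an arbitrary form, so we can make $a=1$. One more element of $R_M$ makes $q=0$.

The resulting matrix fixes $e_1$ and is congruent to $1$ modulo $M$. It preserves the form $x$ modulo $N$, because all the factors do. So it lies in $U^N(S\cap L(M))$.
\end{proof}

\end{document}
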